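# Local Statistics at Linear Degree and the Kesten–Stigum Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Local Statistics hierarchy $\mathrm{LoSt}(D_x,D_G)$ of Banks, Mohanty and Raghavendra is a family of semidefinite programs for detecting planted communities. It succeeds above the Kesten–Stigum (KS) threshold with $D_x=2$. Below the threshold, lower bounds were known only for $D_x=2$.

We prove a lower bound for the whole hierarchy. In both the Stochastic Block Model and the Degree Regular Block Model, at or below the KS threshold, the program fails with $D_x=\Omega(n)$ for every fixed $D_G$ and every fixed error tolerance. Linear degree is best possible in general. The same construction shows that degree-$\Omega(n)$ sum-of-squares does not asymptotically improve on Hoffman's bounds for independent sets and cuts in random regular graphs.

The proof approximates the broadcast process on a tree by a Markov process whose states are exactly independent at large distance. Any such process yields a linear-degree pseudoexpectation on a locally sparse graph.

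## 1 Introduction

The stochastic block model (SBM) is the standard setting in which to ask how hard it is to detect communities in a sparse graph. In its symmetric form, $n$ vertices receive random labels from $[k]$, and each pair is joined with a probability that depends on whether the labels agree. Two parameters matter: the average degree $d$, and the correlation $\lambda$ between the labels at the ends of an edge. *Detection* is the task of telling such a graph from an Erdős–Rényi graph, with error probability $o(1)$.

Decelle et al. [DKMZ11] predicted that efficient detection is possible exactly above the *Kesten–Stigum threshold* $d_{\rm KS}=\lambda^{-2}$. The algorithmic half of this prediction is a theorem [Mas14, MNS18, BLM15, AS18]. For large $k$, exhaustive search succeeds far below $d_{\rm KS}$, so the other half asserts a computational gap.

Banks, Mohanty and Raghavendra [BMR21] introduced the Local Statistics hierarchy as a model of computation in which this gap might be proved. Given a graph, the program searches for a degree-$D_x$ pseudodistribution over labellings that reproduces the planted counts of labelled subgraphs with at most $D_G$ edges. They showed that $D_x=2$ and a large constant $D_G$ suffice above the threshold. Below it, they proved failure for $D_x=2$ in a regular version of the model, and for a simplification of the $D_x=2$ program in the SBM.

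The parameter $D_x$ is the sum-of-squares (SoS) degree, and it governs the running time. Later lower bounds [BBKMW21, KY24] also have $D_x=2$. Yu [Yu26] recently listed higher-degree lower bounds on constant-degree random regular graphs as an open problem, for both Local Statistics and SoS. This paper proves them up to degree $\Omega(n)$.

## 2 Main Results

A block model has parameters $(d,k,M,\pi)$. Here $k\ge2$, $\pi$ is a positive probability vector, and $M$ is a symmetric nonnegative matrix for which $T=M\operatorname{Diag}\pi$ is stochastic. Order the eigenvalues of $T$ as $1=\lambda_1\ge|\lambda_2|\ge\cdots$.

A *pattern* is a graph $H$ with a labelling $\tau:S\to[k]$ of a set $S\subseteq V(H)$ that contains all isolated vertices. Let $c(H)$ be the number of components and $\chi(H)=|V(H)|-|E(H)|$. Put
$$
p_H(G,x)=\sum_{\varphi:V(H)\hookrightarrow[n]}\ \prod_{uv\in E(H)}G_{\varphi(u)\varphi(v)}\prod_{u\in S}x_{\varphi(u),\tau(u)},
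\qquad
L_H=\sum_{\hat\tau|_S=\tau}\ \prod_{u\in V(H)}\pi_{\hat\tau(u)}\prod_{uv\in E(H)}M_{\hat\tau(u)\hat\tau(v)}.
$$
The constant $C_H$ in the next definition depends on the model and is given below.

**Definition 2.1** ([BMR21]). On input $G$, the program $\mathrm{LoSt}(D_x,D_G)$ with tolerance $\delta$ asks for a degree-$D_x$ pseudoexpectation $\tilde{\mathbb E}$ that satisfies $x_{u,i}^2=x_{u,i}$ and $\sum_ix_{u,i}=1$, and obeys
$$
\big|\tilde{\mathbb E}\,p_H(G,x)-C_HL_H\,n^{\chi(H)}\big|\le\delta\, n^{c(H)}
$$
for every pattern with $|S|\le D_x$ and $|E(H)|\le D_G$. It answers "planted" when it is feasible.

A program that is feasible with high probability (w.h.p.) on the null model therefore fails at detection.

**The Stochastic Block Model.** Labels are drawn independently from $\pi$, and vertices with labels $i,j$ are joined with probability $M_{ij}d/n$. The null model is $\mathcal G(n,d/n)$, with $C_H=d^{|E(H)|}$ and $d_{\rm KS}=\lambda_2^{-2}$.

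**Theorem 2.2.** *Let $d\le d_{\rm KS}$. For every $D_G$ and $\delta>0$ there is $c>0$ such that $\mathrm{LoSt}(cn,D_G)$ with tolerance $\delta$ is w.h.p. feasible on $\mathbf G\sim\mathcal G(n,d/n)$.*

**The Degree Regular Block Model.** The planted graph is a uniformly random $d$-regular graph, $d\ge3$, with the group sizes and edge counts prescribed by $\pi$ and $M$. The null model is the uniformly random $d$-regular graph. Here $C_H=d^{-|E(H)|}\prod_vd(d-1)\cdots(d-\deg v+1)$ and $d_{\rm KS}=\lambda_2^{-2}+1$.

**Theorem 2.3.** *Let $d\le d_{\rm KS}$. For every $D_G$ and $\delta>0$ there is $c>0$ such that $\mathrm{LoSt}(cn,D_G)$ with tolerance $\delta$ is w.h.p. feasible on a uniformly random $d$-regular graph.*

Together with the upper bounds of [BMR21], these theorems show that some constant level of the hierarchy achieves detection if and only if $d>d_{\rm KS}$.

Linear degree cannot be improved in general, because a pseudoexpectation of degree $2n$ is a true distribution. For example, planted $k$-coloring has $d_{\rm KS}=(k-1)^2$. When $d>2k\ln k$, a union bound shows that w.h.p. every labelling of $\mathcal G(n,d/n)$ has $\Omega(n)$ monochromatic edges. So for $k\ge6$, $\mathrm{LoSt}(2n,1)$ succeeds strictly below $d_{\rm KS}$.

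When no pair of labels is forbidden, the tolerance can also tend to zero.

**Theorem 2.4.** *In either model, let $d\le d_{\rm KS}$ and suppose all entries of $M$ are positive. For every $D_G$ there is $c>0$ such that $\mathrm{LoSt}(cn,D_G)$ is w.h.p. feasible on the null model at every tolerance $\delta=\omega(n^{-1/2})$.*

For the SBM this is the full meaningful range. At tolerance $O(n^{-1/2})$, fluctuations in the number of edges make the planted graph itself infeasible with constant probability.

**Independent Sets and Cuts.** The construction also applies to the ordinary SoS hierarchy.

**Theorem 2.5.** *Let $d\ge3$ and $b=\lfloor2\sqrt{d-1}\rfloor$, and let $b'\in\{b-1,b\}$ have the parity of $d$. For every $\varepsilon>0$ there is $c>0$ such that, w.h.p. on a random $d$-regular graph, the degree-$cn$ SoS relaxations of Independent Set and Max-Cut have values at least*
$$
\Big(\frac b{d+b}-\varepsilon\Big)n\qquad\text{and}\qquad\Big(\frac12+\frac{b'}{2d}-\varepsilon\Big)|E|.
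$$
*On $\mathcal G(n,d/n)$, their values at degree $\Omega_d(n)$ are w.h.p. at least $(2-o_d(1))\,n/\sqrt d$ and $\big(\frac12+\frac{1-o_d(1)}{\sqrt d}\big)|E|$.*

In the regular case, Hoffman's bound and Friedman's theorem [Fri08] give degree-2 upper bounds of the same form, with $2\sqrt{d-1}$ in place of $b$ and $b'$. In particular, the independent set bound is tight whenever $d-1$ is a perfect square.

**Future Work.** We do not know whether Theorem 2.4 holds when $M$ has zero entries. In particular, our pseudo-colorings leave an $\varepsilon$ fraction of the edges monochromatic. We also keep $D_G$ fixed, and we make no attempt to optimize $c$.

**Related Work.** For Independent Set on $\mathcal G(n,d/n)$ with $d$ a large constant, Kothari, Potechin and Xu [KPX24] proved a lower bound of order $n/(\sqrt d\,D^4)$ at degree $D$, following [JPRTX21] for polylogarithmic $d$. For Max-Cut on random regular graphs, Mohanty, Raghavendra and Xu [MRX20] treated degree 4. The idea of approaching Hoffman's bounds through equitable partitions is from [BBKMW21, KY24], where it gives conditional hardness.

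Linear-degree SoS lower bounds are known for constraint satisfaction problems that support pairwise independence [Gri01, Sch08, BCK15, KMOW17, CdX26]. Section 4 extends that mechanism, and its small subgraphs and closures follow [KMOW17].

Evidence of a different kind for the KS threshold comes from low-degree polynomials [HS17, DHSS25]. Above the threshold, robust recovery was obtained in [DdNS21, MRW24, HHMRS26].

## 3 Technical Overview

**Notation.** We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\rm tr}$ for the trace norm. For functions on a product $\prod_v\Omega_v$, let $\mathcal V_D$ be the span of those that depend on at most $D$ coordinates.

### 3.1 Markov Systems

A *Markov system* on a graph $G$ assigns to each vertex a finite probability space $(\Omega_v,\nu_v)$ of full support. To each edge it assigns a coupling of $\nu_u$ and $\nu_v$, with density $m_{uv}$ relative to $\nu_u\otimes\nu_v$. The system is *positive* if all these densities are strictly positive. On a tree $H\subseteq G$ it defines the Markov chain $\mu_H=\prod_v\nu_v\prod_{uv}m_{uv}$.

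Let $\mathcal H_v\subset L^2(\nu_v)$ be the mean-zero functions, and let $P_{uv}:\mathcal H_v\to\mathcal H_u$ be conditional expectation under the coupling. For a non-backtracking walk $\gamma=(v_0,\dots,v_\ell)$, put $P_\gamma=P_{v_0v_1}\cdots P_{v_{\ell-1}v_\ell}$.

**Definition 3.1.** A system is *$N$-nilpotent* if $P_\gamma=0$ whenever $\gamma$ has length $N$. For $C_0,\rho\ge1$ and $\rho\theta^2<1$, it is *$(C_0,\rho,\theta)$-subcritical* if:

1. every atom of every $\nu_v$ has mass at least $1/C_0$;
2. at most $C_0\rho^\ell$ non-backtracking walks of length $\ell$ start at any vertex;
3. $\|P_\gamma\|\le C_0\theta^\ell$ for every such walk.

The *broadcast system* has $\nu_v=\pi$ and $m_{uv}=M$. For it, $\rho\theta^2<1$ is the Kesten–Stigum condition.

### 3.2 Nilpotence and Sum-of-Squares

Call $G$ *$(N,s)$-sparse* if its girth exceeds $N$ and every set $U$ of at most $s$ vertices spans at most $(1+\frac1{12N})|U|$ edges. Once their short cycles are removed, our random graphs have this property with $s=\Omega(n)$.

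**Theorem 3.2.** *Let $N\ge2$, and consider a positive $N$-nilpotent system on a finite $(N,s)$-sparse graph of maximum degree at most $\Delta$. Put $D=\lfloor s/(500N^2(\Delta+1))\rfloor$. There is a linear functional $\tilde{\mathbb E}$ with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$ for all $f\in\mathcal V_D$. In particular, its marginal on any $w\le D$ vertices is a probability distribution. Moreover:*

*(a) Sets with $w$ vertices in total, at pairwise distance greater than $4Nw$, have independent states.*

*(b) If the girth exceeds $5Nw$, the marginal on each $w$-vertex tree $H\subseteq G$ is $\mu_H$.*

We prove positivity by turning on the interactions gradually and showing that the moment matrix never becomes singular.

### 3.3 Nilpotent Approximation

**Theorem 3.3.** *For every $(C_0,\rho,\theta)$ as above and $\eta\in(0,1)$ there is $N\ge2$ with the following property. Given a $(C_0,\rho,\theta)$-subcritical system $\mu$ on a finite graph $G$ of girth greater than $N$, there are a positive $N$-nilpotent system $\mu'$ on $G$ and maps $\Omega_v'\to\Omega_v$ such that, for every tree $H\subseteq G$, the image of $\mu_H'$ is at least $(1-\eta)^{2|E(H)|}\mu_H$.*

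The new state at $v$ contains a labelling of a large ball around $v$. Only sums of single-site functions carry correlation between distant balls. Below the KS threshold, their covariance can be made finite-range by a perturbation that is small in trace norm on each edge. We realize this perturbation by slightly changing the edge couplings.

Section 4 proves Theorem 3.2. Sections 5 and 6 prove Theorem 3.3. The two are combined in Section 7 for the block models and in Section 8 for independent sets and cuts. Appendix A proves Theorem 2.4.

## 4 Pseudoexpectations from Nilpotent Systems

Let $\kappa_e=m_e-1$ and $\kappa_F=\prod_{e\in F}\kappa_e$. Write $\mathbb E_\nu$ for expectation over independent states $z_v\sim\nu_v$. Call an edge set $F$ *small* if $|F|\le s/4$. For $t\in[0,1]$ define
$$
\tilde{\mathbb E}_tf=\sum_{F\text{ small}}t^{|F|}\,\mathbb E_\nu[f\kappa_F].
$$
The functional in Theorem 3.2 is $\tilde{\mathbb E}_1$.

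### 4.1 Closures

Say that $F$ is *$W$-anchored* if:

- every vertex of degree one in $F$ lies in $W$;
- $F$ has no $N$-edge path whose interior vertices all lie outside $W$ and have degree two in $F$.

If $F$ is not $W$-anchored, then $\mathbb E_\nu[\kappa_F\mid z_W]=0$. Indeed, integrating out a leaf gives zero, and integrating out the interior of such a path $\gamma$ gives the kernel of $P_\gamma=0$.

**Lemma 4.1.** *Every $W$-anchored $F$ satisfies*
$$
|F|\le N\big(3(|F|-|V(F)|)+2|W\cap V(F)|\big).\tag{1}
$$
*If $|W|\le s/(32N)$, then the union $\operatorname{cl}(W)$ of all small $W$-anchored sets is $W$-anchored and has at most $4N|W|$ edges.*

*Proof.* Call a vertex of $F$ a node if it lies in $W$ or has degree at least three. Since the girth exceeds $N$, the set $F$ splits into $m_0$ paths of length less than $N$ joining its $n_0$ nodes. We have $m_0-n_0=|F|-|V(F)|$. Summing degrees gives $2m_0\ge3n_0-2|W\cap V(F)|$, and (1) follows.

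If $F$ is small, sparsity gives $|F|-|V(F)|\le|F|/(12N)$. Then (1) gives $|F|\le4N|W|\le s/8$. Hence the union of two small anchored sets is small. It is also anchored, since a forbidden path in the union would lie entirely in whichever set contains its first edge. ∎

Consequently, if $f$ depends only on $z_W$ and $|W|\le s/(32N)$, then
$$
\tilde{\mathbb E}_tf=\mathbb E_\nu\Big[f\prod_{e\in\operatorname{cl}(W)}(1+t\kappa_e)\Big].\tag{2}
$$
Note that $\operatorname{cl}(W)$ contains the set $E(W)$ of edges inside $W$.

Taking $W=\emptyset$ gives $\tilde{\mathbb E}_t1=1$. Part (a) of the theorem holds because no component of $\operatorname{cl}(W)$ can meet two of the given sets. For part (b), take $W=V(H)$. By the girth assumption $\operatorname{cl}(W)$ is a forest. It contains $E(H)$ and has all its leaves in $W$, so it equals $E(H)$.

### 4.2 Conditioning Preserves Degree

**Lemma 4.2.** *Every set $A_0$ of at most $(\Delta+1)D$ vertices lies in a set $A$ of at most $13N(\Delta+1)D$ vertices with the following property. For each $t$ and each $f\in\mathcal V_D$ there is $\bar f\in\mathcal V_D$, depending only on $z_A$, such that*
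$$
\tilde{\mathbb E}_t[fg]=\mathbb E_\nu\Big[\bar fg\prod_{e\in E(A)}(1+t\kappa_e)\Big]\qquad\text{for every function $g$ of $z_A$.}\tag{3}
$$

*Proof.* Choose $A\supseteq A_0$ with $|A|\le s$ to maximize $|E(A)|-(1+\frac1{6N})|A|$. By sparsity the maximum is at most $-|A|/(12N)$. It is at least $-(1+\frac1{6N})|A_0|$. Therefore $|A|\le13N|A_0|$.

By linearity, assume $f$ depends on $z_Y$ with $|Y|\le D$. Put $W=A\cup Y$, so that $|W|\le s/(32N)$. By (2), identity (3) holds with
$$
\bar f=\sum_{F\subseteq\operatorname{cl}(W)\setminus E(A)}t^{|F|}\,\mathbb E_\nu[f\kappa_F\mid z_A].
$$
Only $W$-anchored sets $F$ contribute, and the term for $F$ depends only on the coordinates in $A\cap(Y\cup V(F))$. It suffices to show that $|A\cap V(F)|\le|Y\setminus A|$.

Let $U$ be the vertex set of a component of $F-A$, and let $F_U$ be the edges of $F$ that meet $U$. Put
$$
a=|A\cap V(F_U)|,\qquad b=|Y\cap U|,\qquad y=|F_U|-|U|.
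$$
We claim $a\le b$, and may assume $a\ge1$. Since $F_U$ is connected, $y\ge a-1\ge0$. Since $F_U$ is $W$-anchored, (1) gives
$$
|F_U|\le N\big(3(y-a)+2(a+b)\big)\le N(3y+2b).
$$
Comparing $A$ with $A\cup U$, which has at most $s$ vertices, gives $y\le|U|/(6N)\le|F_U|/(6N)$. Hence $y\le2b/3$.

If $b=0$, these inequalities force $F_U=\emptyset$, which is impossible. So $a-1\le2b/3<b$, proving the claim. Summing over $U$ finishes the proof. ∎

### 4.3 Positivity

The form $(f,g)\mapsto\tilde{\mathbb E}_t[fg]$ on $\mathcal V_D$ is continuous in $t$ and positive definite at $t=0$. It is enough to show that it is nondegenerate for every $t\in[0,1]$.

Suppose $0\ne f\in\mathcal V_D$ is orthogonal to all of $\mathcal V_D$. Write $f=\sum_{|Y|\le D}f_Y$ for its Efron–Stein decomposition under $\nu$: the term $f_Y$ depends on $z_Y$ and has mean zero in each of these coordinates. Let $S$ be maximal with $f_S\ne0$. Apply Lemma 4.2 with $A_0$ consisting of $S$ and its neighbors.

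The weight in (3) is strictly positive and $\bar f\in\mathcal V_D$. Taking $g=\bar f$ therefore shows that $\bar f=0$. Thus $\tilde{\mathbb E}_t[fg]=0$ for every function $g$ of $z_A$, of any degree. Now take
$$
g=f_S\Big/\prod_{e:\,e\cap S\ne\emptyset}(1+t\kappa_e).
$$
By (2),
$$
\tilde{\mathbb E}_t[f_Yg]=\mathbb E_\nu\Big[f_Yf_S\prod_{e\in\operatorname{cl}(A\cup Y),\ e\cap S=\emptyset}(1+t\kappa_e)\Big].
$$
This vanishes unless $Y\supseteq S$, and it is positive for $Y=S$. By maximality of $S$ we get $\tilde{\mathbb E}_t[fg]>0$, a contradiction. Theorem 3.2 follows. ∎

## 5 A Nilpotent Perturbation of the Linear Statistics

We now begin the proof of Theorem 3.3. In this section and the next, implicit constants depend only on $(C_0,\rho,\theta,\eta)$. First replace each $m_{uv}$ by $(1-\eta)m_{uv}+\eta$. This costs one factor of $1-\eta$ per edge, preserves subcriticality, and ensures $\|P_{uv}\|\le1-\eta$.

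We treat each component of $G$ separately and lift the system to its universal cover $\mathbb T$. Write $|x-y|$ for distance in $\mathbb T$ and $(z_x)_{x\in\mathbb T}$ for the Markov chain. Systems on $\mathbb T$ that are invariant under deck transformations descend to $G$. No nontrivial deck transformation preserves a finite nonempty subtree, so every arbitrary choice below can be made once per orbit. All our objects will thus be invariant.

For a radius $r$, let $B_v$ be the ball of radius $r$ about $v$. Let $\mathcal K_v$ be the space of *linear statistics* $\sum_{x\in B_v}a_x(z_x)$ with $a_x\in\mathcal H_x$, and let $\Pi_v$ be the $L^2$ projection onto it.

**Proposition 5.1.** *There are constants $\beta>0$ and $q$ such that the following holds for all large $R$. If $G$ has girth greater than $R$ and $r=4qR$, there are operators $Q_{uv}=Q_{vu}^*:\mathcal K_v\to\mathcal K_u$ on the edges of $\mathbb T$ with*
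$$
\big\|Q_{uv}-\Pi_u|_{\mathcal K_v}\big\|_{\rm tr}=O(R^4e^{-\beta R}),
$$
*whose product along any path of length $N_0=N_0(R)$ is zero.*

We use one standard fact about triangular truncation. For a block matrix with $m$ ordered blocks, extracting the strictly lower or strictly upper part increases the operator norm or the trace norm by a factor of at most $\lceil\log_2m\rceil$. To see this, group the off-diagonal blocks by the leading binary digit at which their indices differ. Each group is obtained by passing to a block diagonal and then restricting rows and columns.

### 5.1 The Covariance and Its Inverse

Consider invariant block matrices $X=(X(x,y))$ acting on $\mathcal H=\bigoplus_x\mathcal H_x$. Say $X$ has *range* $R$ if $X(x,y)=0$ whenever $|x-y|>R$.

For $\beta\ge0$, let $\|X\|_\beta$ be the operator norm of the scalar matrix $\big(e^{\beta|x-y|}\|X(x,y)\|\big)$. For an edge $e$, let $\chi_e$ be the projection onto one side of $e$, and let $w_e$ be multiplication by $\exp(\beta\operatorname{dist}(x,e))$. Define
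$$
\partial_eX=\chi_eX-X\chi_e,\qquad[X]_\beta=\sup_e\|w_e(\partial_eX)w_e\|_{\rm tr},\qquad|||X|||_\beta=\|X\|_\beta+[X]_\beta.
$$
The norm $\|\cdot\|_\beta$ is submultiplicative and does not increase when blocks are set to zero. Also $\|w_e^{\pm1}Xw_e^{\mp1}\|\le\|X\|_\beta$. The Leibniz rule then gives $[XY]_\beta\le[X]_\beta\|Y\|_\beta+\|X\|_\beta[Y]_\beta$. So $|||\cdot|||_\beta$ defines a Banach algebra $\mathcal A_\beta$, closed under adjoints.

Fix $\beta>0$ with $e^\beta\theta\sqrt\rho<1$. Let $K_t(x,y)=t^{|x-y|}P_\gamma$, where $\gamma$ is the path from $x$ to $y$ and $K_t(x,x)=I$. Then $K=K_1$ is the covariance matrix of the linear statistics.

**Lemma 5.2.** *The matrix $K$ has an inverse $\Gamma$, and both have norm $O(1)$ in $\mathcal A_\beta$. Moreover $\Gamma=SS^*$, where $S=S_1\cdots S_q$, $q=O(1)$, and $|||S_i-I|||_\beta\le1/20$.*

*Proof.* Root $\mathbb T$ and apply Schur's test with weights $\rho^{-\operatorname{depth}(x)/2}$. At most $C_0\rho^j$ vertices are reached from $x$ by $i$ steps toward the root followed by $j$ steps away from it. So for $t\in[0,1]$,
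$$
\|K_t\|_\beta\le C_0^2\sum_{i,j\ge0}(e^\beta\theta\sqrt\rho)^{i+j}=O(1).
$$
Across an edge $uv$ we have $K_t(x,y)=K_t(x,u)\,tP_{uv}\,K_t(v,y)$. After weighting, the two outer factors have squared Hilbert–Schmidt norm $O\big(\sum_j\rho^j(e^\beta\theta)^{2j}\big)=O(1)$. Hence $[K_t]_\beta=O(1)$.

Let $K_{t,e}\succeq\eta I$ be the principal submatrix of $K_t$ on the endpoints of $e$. As in the weighted Ihara–Bass formula [WF11], set
$$
\Gamma_t=\sum_eK_{t,e}^{-1}-\sum_x(\deg x-1)I_x,
$$
where $I_x$ is the projection onto $\mathcal H_x$. Apply $K_{t,e}^{-1}$ to column $y$ of $K_t$. The result is $K_t(v,y)$ at the endpoint $v$ nearer to $y$, and zero at the other endpoint. Summing over edges gives $\Gamma_tK_t=I$.

Both $\Gamma_t$ and its derivative $\dot\Gamma_t$ have range one and bounded blocks. Solve $\dot S(t)=\frac12\dot\Gamma_tK_tS(t)$ with $S(0)=I$ in $\mathcal A_\beta$. Then $S(t)S(t)^*$ and $\Gamma_t$ both solve
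$$
\dot X=\tfrac12\dot\Gamma_tK_tX+\tfrac12XK_t\dot\Gamma_t,\qquad X(0)=I,
$$
so they are equal. Take the $S_i$ to be the propagators over sufficiently short time intervals. ∎

### 5.2 A Finite-Range Covariance with a Finite-Range Inverse

The next step truncates triangular factors, as in the sparse Cholesky approximations of spatial statistics [Vec88].

**Lemma 5.3.** *For large $R$ there is a positive definite $K'$ of range $e^{O(R)}$, whose inverse $\Gamma'$ has range $r=4qR$, such that $|||K'-K|||_0=O(R^3e^{-\beta R})$.*

*Proof.* Color $G$ with $m=e^{O(R)}$ ordered colors, so that distinct vertices within distance $R$ get different colors. By the girth assumption, the lifted coloring of $\mathbb T$ has the same property. Let $X_-$ keep the blocks $X(x,y)$ for which $x$ has a larger color than $y$, and let $X_+=X-X_-$.

Fix a factor $S_i$. The map $Z\mapsto S_i-I-Z_-Z_+$ is a contraction of the ball $\|Z\|_\beta\le1/10$. Its fixed point gives $S_i=LU$, with $L=I+Z_-$ and $U=I+Z_+$. These matrices and their inverses are triangular and have $\|\cdot\|_\beta$-norm at most 2. In the identity
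$$
L^{-1}(\partial_eS_i)U^{-1}=L^{-1}\partial_eL+(\partial_eU)U^{-1},
$$
the two terms on the right are the parts $(\cdot)_-$ and $(\cdot)_+$ of the left side. Triangular truncation commutes with multiplication by $w_e$. Therefore $[L]_\beta,[U]_\beta=O(\log m)=O(R)$.

Obtain $L'$ and $U'$ by deleting all blocks with $|x-y|>R$. Then $\|L-L'\|_0\le2e^{-\beta R}$. The submatrix of $\partial_eL$ between depths $i$ and $j$ on opposite sides of $e$ has trace norm at most $e^{-\beta(i+j)}[L]_\beta$. It is deleted exactly when $i+j\ge R$. So $[L-L']_0=O(R^2e^{-\beta R})$, and the same estimates hold for $U$. Thus $S_i'=L'U'$ satisfies $|||S_i'-S_i|||_0=O(R^3e^{-\beta R})$.

Truncation removed every block between distinct vertices of the same color. So each of $L'$ and $U'$ is an invertible vertex-diagonal matrix plus a strictly triangular one. Their inverses are Neumann series with at most $m$ terms, and have range $mR$.

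Put $S'=S_1'\cdots S_q'$, $\Gamma'=S'S'^*$ and $K'=\Gamma'^{-1}$. The ranges are as claimed. The estimate follows because multiplication and inversion are locally Lipschitz in $\mathcal A_0$. ∎

Identify $\mathcal K_v$ with $\bigoplus_{x\in B_v}\mathcal H_x$, so that its $L^2$ inner product is $\langle a,Kb\rangle$. Let $\Pi_v'$ be the projection of $\mathcal H$ onto $\mathcal K_v$ that is orthogonal for $\langle a,K'b\rangle$.

**Lemma 5.4.** *Along any path, $\Pi'_{v_0}\Pi'_{v_1}\cdots\Pi'_{v_\ell}=\Pi'_{v_0}\Pi'_{v_\ell}$. This is zero once $\ell$ exceeds $2r$ plus the range of $K'$.*

*Proof.* For an edge $uv$, let $J=B_u\cap B_v$. Let $X_u$ and $X_v$ be the remaining vertices on the two sides; they are more than $r$ apart.

Let $b$ be supported on $J\cup X_v$. Its $K'$-projection onto the vectors supported on $J\cup X_u$ has the form $b-\Gamma'h$, with $h$ supported on $X_v$. Since $\Gamma'$ has range $r$, this vector vanishes on $X_u$. So it is supported on $J$ and equals $\Pi_u'b$.

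Taking $u=v_1$ and $v=v_2$ gives $\Pi'_{v_0}\Pi'_{v_1}\Pi'_{v_\ell}=\Pi'_{v_0}\Pi'_{v_\ell}$. The first claim follows by induction. The second holds because distant balls are $K'$-orthogonal. ∎

### 5.3 Proof of Proposition 5.1

We transport the projections $\Pi_v'$ back to the original inner product, using isometries that change little from one vertex to the next.

Consider a finite-dimensional Hilbert space split into at most $n_0=r+2$ ordered orthogonal layers. Let $\mathcal TX$ be the strictly upper part of $X$ plus half of its diagonal blocks. The map $\mathcal T$ has norm at most $n_0$ for both the operator and trace norms. If $\Xi$ is self-adjoint and $\|\Xi\|\le1/(16n_0^2)$, then
$$
Y\mapsto\mathcal T(\Xi-Y^*Y)
$$
is a contraction of the ball $\|Y\|\le1/(4n_0)$. Write $\Phi(\Xi)=I+Y$, where $Y$ is the fixed point. It is upper triangular. Adding the fixed-point equation to its adjoint, and subtracting two such equations, gives respectively
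$$
\Phi(\Xi)^*\Phi(\Xi)=I+\Xi,\qquad\|\Phi(\Xi)-\Phi(\Xi^\circ)\|_{\rm tr}\le2n_0\|\Xi-\Xi^\circ\|_{\rm tr}.\tag{4}
$$
By uniqueness, the construction commutes with restriction to an initial segment of the layers.

On $\mathcal K_v$, with the $L^2$ inner product, take as layers the successive orthogonal complements for the balls of radii $0,\dots,r$ about $v$. Let $\Xi$ represent the form $\langle a,(K'-K)b\rangle$. Then $\|\Xi\|\le\|\Gamma\|\,\|K'-K\|$, which is small enough for large $R$. So $\Phi_v=\Phi(\Xi)$ is an isometry from $(\mathcal K_v,K')$ to $(\mathcal K_v,K)$. Define
$$
Q_{uv}=\Phi_u\Pi_u'\Phi_v^{-1}.
$$
Then $Q_{uv}=Q_{vu}^*$, and products along long paths vanish by Lemma 5.4.

For the trace-norm bound, work in $\mathcal K_u+\mathcal K_v$, with $\Xi$ defined in the same way. Add one last layer to the layering for $u$, and likewise for $v$. This gives isometries $\hat\Phi_u,\hat\Phi_v$ that extend $\Phi_u,\Phi_v$. Since $\hat\Phi_u$ preserves $\mathcal K_u$,
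$$
Q_{uv}-\Pi_u=\Pi_u(\hat\Phi_u-\hat\Phi_v)\Phi_v^{-1}\qquad\text{on }\mathcal K_v.\tag{5}
$$

Let $\mathcal C=\mathcal H_u+\mathcal H_v$. For $1\le j\le r$, let $\mathcal U_j$ be the span of the innovations $g(z_x)-\mathbb E[g(z_x)\mid z_{x^-}]$, where $x$ is on $u$'s side at distance $j$ from $u$ and $x^-$ is its neighbor toward $u$. Define $\mathcal W_j$ in the same way on $v$'s side. By the Markov property these spaces are mutually orthogonal. The layers for $u$ are
$$
\mathcal H_u,\quad(\mathcal C\ominus\mathcal H_u)\oplus\mathcal U_1,\quad\mathcal U_2\oplus\mathcal W_1,\quad\dots,\quad\mathcal U_r\oplus\mathcal W_{r-1},\quad\mathcal W_r,
$$
and those for $v$ are symmetric. The two layerings induce the same order within $\mathcal U=\bigoplus\mathcal U_j$, and the same order within $\mathcal W=\bigoplus\mathcal W_j$.

Let $\Xi^\circ$ keep only the $\mathcal U$–$\mathcal U$ and $\mathcal W$–$\mathcal W$ blocks of $\Xi$. Started from $Y=0$, the two fixed-point iterations for $\Xi^\circ$ coincide. So (4) gives $\|\hat\Phi_u-\hat\Phi_v\|_{\rm tr}\le4n_0\|\Xi-\Xi^\circ\|_{\rm tr}$.

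Finally, $\dim\mathcal C\le2C_0$, and $\mathcal U$ and $\mathcal W$ are supported on opposite sides of $uv$. Hence
$$
\|\Xi-\Xi^\circ\|_{\rm tr}\le4C_0\|\Xi\|+2\|\Gamma\|\,[K'-K]_0=O(R^3e^{-\beta R}).
$$
With (5), this proves the proposition. ∎

## 6 Proof of Theorem 3.3

Take a singular value decomposition on each edge:
$$
Q_{uv}-\Pi_u|_{\mathcal K_v}=\sum_is_{uv,i}\,f_{uv,i}\otimes f_{vu,i}.
$$
Here $f_{uv,i}\in\mathcal K_u$ has unit $L^2$ norm, $s_{uv,i}=s_{vu,i}\ge0$, and $\sum_is_{uv,i}=O(R^4e^{-\beta R})$. We would like to add this kernel to an edge density, but the functions $f_{uv,i}$ may take very large values. We first replace them by bounded functions with the same correlations.

### 6.1 Truncation

Call $u$ the *home* of the index $\alpha=(u,v,i)$. Revealing $B_u$ outward from $u$ writes $f_\alpha$ as a sum of martingale differences
$$
\xi_x=g_x(z_x)-\mathbb E[g_x(z_x)\mid z_{x^-}],\qquad g_x\in\mathcal H_x,
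$$
with $\xi_u=g_u(z_u)$. We have $\|\xi_x\|_\infty^2\le4C_0\|g_x\|_2^2$ and $\|\xi_x\|_2^2\ge\eta\|g_x\|_2^2$. So $\sum_x\|\xi_x\|_\infty^2\le4C_0/\eta$, and Azuma's inequality gives
$$
\|f_\alpha\mathbf 1_{|f_\alpha|>R}\|_2=e^{-\Omega(R^2)}.
$$
Let $h_\alpha$ be the component of $f_\alpha\mathbf 1_{|f_\alpha|>R}$ orthogonal to the constants and to $\mathcal K_u$. On $\mathbb R\oplus\mathcal K_u$, the supremum norm is at most $e^{O(R)}$ times the $L^2$ norm. Therefore $\|f_\alpha-h_\alpha\|_\infty\le R+1$ for large $R$.

The $h_\alpha$ are slightly correlated with one another, and we cancel these correlations exactly. For each unordered pair of distinct indices $\alpha,\alpha'$ whose homes are within distance $2r$, introduce an independent uniform sign $\omega_{\alpha\alpha'}=\omega_{\alpha'\alpha}$. Choose reals $\zeta_{\alpha\alpha'},\zeta_{\alpha'\alpha}$ of equal modulus whose product is $-\mathbb E[h_\alpha h_{\alpha'}]$. Set
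$$
g_\alpha=-h_\alpha+\sum_{\alpha'}\zeta_{\alpha\alpha'}\,\omega_{\alpha\alpha'},\qquad\tilde f_\alpha=f_\alpha+g_\alpha.
$$
The sum has $e^{O(R)}$ terms, each of size $e^{-\Omega(R^2)}$. So $\|\tilde f_\alpha\|_\infty\le2R$ for large $R$.

Let the new state $Z_v$ consist of $z_{B_v}$ and all signs $\omega_{\alpha\alpha'}$ for which the path between the two homes contains $v$. Each underlying variable belongs to the states of a connected set of vertices. Given $Z_v$, the remaining variables in different branches at $v$ are independent. Thus $(Z_v)$ is a Markov chain on $\mathbb T$.

Conditional expectation given $Z_u$ has two further properties:

- It maps every $\mathcal K_w$ into $\mathcal K_u$.
- If $|u-w|>2r$, it maps every mean-zero function of $Z_w$ into $\mathcal K_u$. Indeed, no signs are shared, and a single vertex of $B_u$ separates the two balls.

If $\alpha$ has home $u$, then $g_\alpha$ is a mean-zero function of $Z_u$ orthogonal to $\mathcal K_u$. These properties and the choice of the $\zeta$'s give
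$$
g_\alpha\perp\mathcal K_w\ \text{ for all }w,\qquad g_\alpha\perp L^2(Z_w)\ \text{ if }|u-w|>2r,\qquad g_\alpha\perp\tilde f_{\alpha'}\ \text{ if }\alpha'\ne\alpha.\tag{6}
$$

### 6.2 The New Couplings

Let $\bar m_{uv}$ be the edge densities of the chain $(Z_v)$. Keep its vertex laws, and define
$$
m'_{uv}=\eta+(1-\eta)\Big(\bar m_{uv}+\sum_is_{uv,i}\,\tilde f_{uv,i}(Z_u)\,\tilde f_{vu,i}(Z_v)\Big).
$$
The sum has mean zero in each argument, so the marginals are correct. Its supremum norm is $O(R^6e^{-\beta R})$. Fix $R$ so large that this is at most $\eta/2$. Then
$$
m'_{uv}\ge(1-\eta)\bar m_{uv}+\eta/2.
$$
So the new system is positive, and the maps $Z_v\mapsto z_v$ give the domination required in Theorem 3.3.

### 6.3 Nilpotence

All expectations below refer to the chain $(Z_v)$. Fix a path $v_0,v_1,\dots$ and a mean-zero function $\psi_0$ of $Z_{v_0}$. Up to factors of $1-\eta$, the new transfer operators produce
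$$
\psi_{j+1}=\mathbb E[\psi_j\mid Z_{v_{j+1}}]+\sum_ib_{j,i}\,\tilde f_{v_{j+1}v_j,i},\qquad b_{j,i}=s_{v_jv_{j+1},i}\,\mathbb E[\tilde f_{v_jv_{j+1},i}\,\psi_j].
$$
By the Markov property,
$$
\psi_j=\mathbb E\Big[\psi_0+\sum_{l<j}\sum_ib_{l,i}\,\tilde f_{v_{l+1}v_l,i}\ \Big|\ Z_{v_j}\Big].
$$
The index $(v_j,v_{j+1},i)$ differs from all the indices in this sum. So for $j>2r$, (6) shows that $g_{v_jv_{j+1},i}\perp\psi_j$.

Put $a_j=\Pi_{v_j}\psi_j$. The difference $\psi_j-a_j$ is orthogonal to every $\mathcal K_w$. For $j>2r$ we therefore have
$$
b_{j,i}=s_{v_jv_{j+1},i}\,\mathbb E[f_{v_jv_{j+1},i}\,a_j],\qquad a_{j+1}=\Pi_{v_{j+1}}a_j+\sum_ib_{j,i}f_{v_{j+1}v_j,i}=Q_{v_{j+1}v_j}a_j.
$$
By Proposition 5.1, $a_j=0$ and $b_{j,i}=0$ for all $j\ge j_0=2r+1+N_0$. From then on $\psi_j=\mathbb E[\psi_{j_0}\mid Z_{v_j}]$. When $j>j_0+2r$ this lies in $\mathcal K_{v_j}$, so $\psi_j=a_j=0$.

The system is thus $N$-nilpotent with $N=N_0+4r+2$. Since $N>R$, the girth hypothesis of Proposition 5.1 is met. ∎

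## 7 Lower Bounds in the Block Models

Let $\mathbf G$ be drawn from either null model. Put $\rho_0=d$ in the Erdős–Rényi case and $\rho_0=d-1$ in the regular case. An *occurrence* of $H$ is an injective homomorphism $H\to\mathbf G$. We write $O_P$ for bounds in probability. The following is the standard moment computation for subgraph counts; see [BMR21].

**Fact 7.1.** *A fixed graph $H$ has $O_P(n^{\chi(H)})$ occurrences. A fixed forest has $C_Hn^{c(H)}+O_P(n^{c(H)-1/2})$ occurrences.*

### 7.1 Construction of the SDP Solution

**Lemma 7.2.** *Let $\rho>\max(\rho_0,1)$ and $\varepsilon>0$. There is $C_0$ such that, for all $N$ and $g$, there is $a>0$ for which the following holds w.h.p. Deleting the edges that meet some set $X$ of at most $\varepsilon n$ vertices leaves an $(N,an)$-sparse graph $G'$ of girth greater than $g$, with at most $C_0\rho^\ell$ non-backtracking walks of length $\ell$ from each vertex.*

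*Proof.* Choose $t$ with $2(\rho_0/\rho)^t<\varepsilon/3$, and an integer $\Delta>3d/\varepsilon$. Let $X$ contain the vertices that start more than $\rho^t$ paths of length $t$, have degree greater than $\Delta$, or lie on a cycle of length at most $\max(t,N,g)$. By Fact 7.1, $|X|\le\varepsilon n$ w.h.p. Cutting walks into pieces of length $t$ gives the growth bound with $C_0=\Delta^t$.

In either model, any given $j\le dn/4$ edges are all present with probability $O((C/n)^j)$. Take $j=\lfloor(1+\frac1{12N})u\rfloor+1$. The expected number of $u$-sets that violate sparsity is at most a constant times
$$
\binom nu\binom{u^2}j\Big(\frac Cn\Big)^j\le\Big(C'(u/n)^{1/(12N)}\Big)^u.
$$
For small $a$, the sum over $u\le an$ is $o(1)$. ∎

**Proposition 7.3.** *Let $d\le d_{\rm KS}$, $\varepsilon>0$ and $w\in\mathbb N$. There are constants $c,\ell>0$ such that w.h.p. there exist a set $X$ of at most $\varepsilon n$ vertices, finite state spaces $\Omega'_v$, label maps $\sigma_v:\Omega'_v\to[k]$, and a normalized functional $\tilde{\mathbb E}$ that is nonnegative on squares from $\mathcal V_{cn}$, such that:*

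*(a) Sets with at most $w$ vertices in total, at pairwise distance greater than $\ell$, have independent states.*

*(b) On each tree in $\mathbf G-X$ with at most $w$ vertices, the law of the labels is at least $1-\varepsilon$ times the broadcast law.*

*Proof.* Choose $\eta>0$ with $(1-\eta)^{3w}\ge1-\varepsilon$. The system with $\nu_v=\pi$ and $m_{uv}=(1-\eta)M+\eta$ has $\|P_{uv}\|\le\theta=(1-\eta)|\lambda_2|$. Since $d\le d_{\rm KS}$, there is $\rho>\max(\rho_0,1)$ with $\rho\theta^2<1$.

Take $C_0$ from Lemma 7.2, enlarged to be at least $1/\min_i\pi_i$. Take $N$ from Theorem 3.3, and then take $G'$ from Lemma 7.2 with $g=5Nw$. Apply Theorem 3.3 on $G'$, followed by Theorem 3.2. ∎

### 7.2 Matching Local Statistics

*Proof of Theorems 2.2 and 2.3.* Let $C^*$ be the maximum of $C_H$ over graphs with at most $D_G$ edges. Choose $j_0$ with $C^*(\max_i\pi_i)^{j_0}\le\delta/2$. Apply Proposition 7.3 with $w=2D_G+j_0$ and a small $\varepsilon$, and substitute $x_{u,i}=\mathbf 1[\sigma_u=i]$. This gives a pseudoexpectation of degree $cn$ that satisfies the hard constraints.

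First consider the finitely many patterns with at most $j_0$ isolated vertices. We show that they are matched within $\frac\delta2n^{c(H)}$. Every monomial has pseudoexpectation in $[0,1]$. So if $H$ has a cycle, both $\tilde{\mathbb E}p_H$ and its target are $O_P(n^{c(H)-1})$.

Now let $H$ be a forest. We discard two kinds of occurrences.

- *Two components are within distance $\ell$.* Adding a connecting path reduces the number of components, so Fact 7.1 bounds the number of these by $O_P(n^{c(H)-1})$.
- *The occurrence meets $X$.* Fix a vertex of a component $J$, and let $Y_v$ count the occurrences of $J$ that send it to $v$. Then $\sum_vY_v^2$ is a finite sum of counts of connected graphs, so it is $O(n)$ w.h.p. By Cauchy–Schwarz, $O(\sqrt\varepsilon\,n^{c(H)})$ occurrences of $H$ meet $X$. The implicit constant depends only on $d$ and $w$.

By Proposition 7.3, each remaining occurrence has the prescribed labels with pseudoprobability $L_H\pm w\varepsilon$. Hence
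$$
\tilde{\mathbb E}p_H=\big(C_HL_H+O(\sqrt\varepsilon)+o(1)\big)n^{c(H)},
$$
which suffices when $\varepsilon$ is small.

Finally, suppose $H$ has $j>j_0$ isolated vertices. Obtain $H_0$ by keeping only $j_0$ of them. The target for $H_0$ is at most $\frac\delta2n^{c(H_0)}$, so
$$
0\le\tilde{\mathbb E}p_H\le n^{j-j_0}\,\tilde{\mathbb E}p_{H_0}\le\delta n^{c(H)}.\tag{7}
$$
The target for $H$ also lies in $[0,\delta n^{c(H)}]$, so its constraint holds. ∎

## 8 Lower Bounds for Independent Sets and Cuts

Let $B$ be an irreducible $k\times k$ matrix of nonnegative integers with row sums $d\ge3$, and let $\pi$ be a probability vector with $\pi_iB_{ij}=\pi_jB_{ji}$. Assume that every eigenvalue of $B$ other than $d$ has modulus at most $2\sqrt{d-1}$.

**Proposition 8.1.** *Let $\mathbf G$ be a random $d$-regular graph, or an Erdős–Rényi graph of constant average degree with its vertices of degree greater than $d$ removed. For every $\varepsilon>0$, w.h.p. after removing $o(n)$ further vertices, there is a degree-$\Omega(n)$ pseudoexpectation over labellings with $\tilde{\mathbb E}x_{u,i}=\pi_i$ and*
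$$
\tilde{\mathbb E}\,x_{u,i}x_{v,j}\ge(1-\varepsilon)\,\pi_iB_{ij}/d\qquad\text{on every edge }uv.
$$

*Proof.* Let the state of a vertex be a label $i\sim\pi$, together with a uniformly ordered list containing $B_{ij}$ copies of each $j$. Assign distinct positions in the list to the incident edges. To couple $u$ and $v$, draw $(i,j)$ with probability $\pi_iB_{ij}/d$. Then draw the two states independently, conditioned on having these labels and on listing each other's label in the position of $uv$.

Along a non-backtracking walk, consecutive pairs of labels form a Markov chain with transition operator $\mathsf B/(d-1)$, where
$$
\mathsf Bf(i,j)=\sum_lB_{jl}f(j,l)-f(j,i).
$$
Suppose $Bh=\alpha h$ with $\alpha\ne d$. The span of the functions $h(i)$ and $h(j)$ is invariant under $\mathsf B$ and is annihilated by $\mathsf B^2-\alpha\mathsf B+(d-1)$. Both roots of this polynomial have modulus $\sqrt{d-1}$. These spaces and the constants span all functions of the form $h_1(i)+h_2(j)$. Modulo such functions, $\mathsf B$ is an involution.

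So on mean-zero functions the chain has spectral radius at most $(d-1)^{-1/2}$. Replacing $m_{uv}$ by $(1-\eta)m_{uv}+\eta$ makes the system subcritical with $\rho=d-1$. Remove the vertices on short cycles; the remaining graph is $(N,\Omega(n))$-sparse, as in Lemma 7.2. Now apply Theorems 3.3 and 3.2 with $\eta$ small. ∎

*Proof of Theorem 2.5.* Use the matrices
$$
\begin{pmatrix}0&d\\b&d-b\end{pmatrix}\qquad\text{and}\qquad\frac12\begin{pmatrix}d-b'&d+b'\\d+b'&d-b'\end{pmatrix},
$$
whose second eigenvalues are $-b$ and $-b'$. The second matrix gives the Max-Cut bound directly.

The first has $\pi_1=b/(d+b)$, and $\tilde{\mathbb E}x_{u,1}x_{v,1}\le\varepsilon$ on edges. Set $y_u=0$ on removed vertices. Elsewhere set $y_u=x_{u,1}\prod_{v\sim u}(1-x_{v,1})$, the product being over the remaining neighbors. These variables satisfy the independent set axioms identically, and $\tilde{\mathbb E}y_u\ge\pi_1-d\varepsilon$. The substitution divides the degree by at most $d+1$. Rescaling $\varepsilon$ gives the regular case.

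For $\mathcal G(n,d/n)$, use the matrices with row sums $\lceil d+d^{2/3}\rceil$. Only an $e^{-\Omega(d^{1/3})}$ fraction of the vertices and edges is removed. ∎

## References

- [AS18] E. Abbe, C. Sandon. Proof of the achievability conjectures for the general stochastic block model. *Comm. Pure Appl. Math.*, 2018.
- [BBKMW21] A. Bandeira, J. Banks, D. Kunisky, C. Moore, A. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. COLT 2021.
- [BCK15] B. Barak, S. O. Chan, P. Kothari. Sum of squares lower bounds from pairwise independence. STOC 2015.
- [BLM15] C. Bordenave, M. Lelarge, L. Massoulié. Non-backtracking spectrum of random graphs. FOCS 2015.
- [BMR21] J. Banks, S. Mohanty, P. Raghavendra. Local statistics, semidefinite programming, and community detection. SODA 2021; arXiv:1911.01960.
- [CdX26] S. O. Chan, T. d'Orsi, J. Xu. Strongly refuting random CSP without literals. arXiv:2604.27336.
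- [DdNS21] J. Ding, T. d'Orsi, R. Nasser, D. Steurer. Robust recovery for stochastic block models. FOCS 2021.
- [DHSS25] J. Ding, Y. Hua, L. Slot, D. Steurer. Low-degree evidence for computational transition of recovery rate in stochastic block model. NeurIPS 2025.
- [DKMZ11] A. Decelle, F. Krzakala, C. Moore, L. Zdeborová. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. *Phys. Rev. E*, 2011.
- [Fri08] J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. *Mem. AMS*, 2008.
- [Gri01] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. *Theoret. Comput. Sci.*, 2001.
- [HHMRS26] S. Hopkins, Y. Hua, S. Mohanty, A. Rajaraman, D. Steurer. Optimal robust community detection. arXiv:2611.25157.
- [HS17] S. Hopkins, D. Steurer. Efficient Bayesian estimation from few samples. FOCS 2017.
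- [JPRTX21] C. Jones, A. Potechin, G. Rajendran, M. Tulsiani, J. Xu. Sum-of-squares lower bounds for sparse independent set. FOCS 2021.
- [KMOW17] P. Kothari, R. Mori, R. O'Donnell, D. Witmer. Sum of squares lower bounds for refuting any CSP. STOC 2017.
- [KPX24] P. Kothari, A. Potechin, J. Xu. Sum-of-squares lower bounds for independent set in ultra-sparse random graphs. STOC 2024.
- [KY24] D. Kunisky, X. Yu. Computational hardness of detecting graph lifts and certifying lift-monotone properties of random regular graphs. arXiv:2404.17012.
- [Mas14] L. Massoulié. Community detection thresholds and the weak Ramanujan property. STOC 2014.
- [MNS18] E. Mossel, J. Neeman, A. Sly. A proof of the block model threshold conjecture. *Combinatorica*, 2018.
- [MRW24] S. Mohanty, P. Raghavendra, D. Wu. Robust recovery for stochastic block models, simplified and generalized. STOC 2024.
- [MRX20] S. Mohanty, P. Raghavendra, J. Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. STOC 2020.
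- [Sch08] G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.
- [Vec88] A. Vecchia. Estimation and model identification for continuous spatial processes. *J. Roy. Statist. Soc. B*, 1988.
- [WF11] Y. Watanabe, K. Fukumizu. Loopy belief propagation, Bethe free energy and graph zeta function. Preprint, 2011.
- [Yu26] X. Yu. Analysis of polynomial threshold functions on random regular graphs. arXiv:2608.28539.

## Appendix A: Vanishing Error Tolerance

We prove Theorem 2.4 by correcting the solution from Section 7 with local relabellings. Write $m=D_G$. For a labelling $\sigma$, let $p(\sigma)$ be the vector of counts of all tree patterns $J$ with at most $m$ edges. Its target is $nt$, where $t_J=C_JL_J$.

Consider a rooted tree that occurs as a radius-$m$ ball in the local limit, which is the Poisson Galton–Watson tree or the $d$-regular tree. A *move* is such a tree with an ordered pair of labellings that differ only at the root. Its *effect* is the change in $p$ when the move is performed at a vertex with that ball. Let $\mathcal S$ be the span of all effects. Fix moves whose effects form a basis of $\mathcal S$, together with their reversals.

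Apply Proposition 7.3 with $w$ large in terms of $m$ and these moves, and with $\varepsilon$ to be chosen.

**The error lies almost in $\mathcal S$.** In both the null and planted models, w.h.p. all degrees are at most $\log n$, and only $\log^{O(1)}n$ vertices have a cycle in their radius-$m$ ball. Let $\phi\perp\mathcal S$ be a unit vector. Then $\phi\cdot p(\sigma)$ depends only on the labels of these exceptional vertices. It therefore differs by $\log^{O(1)}n$ from $\phi\cdot p(\mathbf 1)$, where $\mathbf 1$ is the constant labelling.

The entries of $p(\mathbf 1)$ are zeros or unlabelled tree counts. So $p(\mathbf 1)=nt^0+O_P(\sqrt n)$ in the null model, for a fixed vector $t^0$. In the planted model, each tree pattern has count $C_JL_Jn+o(n)$ w.h.p. [BMR21]. There, $p(\mathbf 1)=nt^0+o(n)$, and the planted labelling has $p=nt+o(n)$. Hence $\phi\cdot t=\phi\cdot t^0$.

It follows that
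$$
\tilde{\mathbb E}\,p(\sigma)-nt=\xi+O_P(\sqrt n),\qquad\xi\in\mathcal S.
$$
By Section 7.2, $\|\xi\|=O(\sqrt\varepsilon\,n)$ w.h.p.

**Correcting the error.** By local convergence, for each fixed move we can w.h.p. choose $\Omega(n)$ vertices with the required ball, with all the chosen balls disjoint. The implicit constant does not depend on $\varepsilon$. Discard the at most $\varepsilon n$ balls that meet $X$.

Add an independent coin to the state of each remaining center, with a bias that depends on its move. Perform the move when the coin lands heads and the ball carries the move's first labelling. Independent coins preserve positivity. Each new label depends on boundedly many states, so the degree remains $\Omega(n)$.

Because $M$ is entrywise positive, the first labelling appears with pseudoprobability bounded below uniformly in $\varepsilon\le1/2$. No occurrence of a tree pattern contains two centers, so effects add. By choosing the biases, we can thus shift $\tilde{\mathbb E}p$ by any vector in $\mathcal S$ of norm at most $c_0n$, where $c_0>0$ does not depend on $\varepsilon$.

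Fix $\varepsilon$ small enough and shift by $-\xi$. All tree patterns now have error $O_P(\sqrt n)$.

**The remaining patterns.** Patterns with cycles still have error $O_P(n^{c(H)-1})$. Labels on distant bounded sets are still independent. So for a forest with components $J_1,\dots,J_{c(H)}$ and no isolated vertices,
$$
\tilde{\mathbb E}p_H=\prod_i\tilde{\mathbb E}p_{J_i}+O_P(n^{c(H)-1}),
$$
and the error is $O_P(n^{c(H)-1/2})$.

For isolated vertices, let $n_i=\sum_ux_{u,i}$. The same independence gives $\tilde{\mathbb E}(n_i-\pi_in)^2=O_P(n)$. Let $H^+$ be $H$ with one more isolated vertex, labelled $i$. Applying Cauchy–Schwarz to each monomial of $p_H$ gives
$$
\tilde{\mathbb E}p_{H^+}=\pi_in\,\tilde{\mathbb E}p_H+O_P\big((\sqrt n+|V(H)|)\,n^{c(H)}\big),
$$
uniformly in $H$. Since $\max_i\pi_i<1$, the normalized errors sum geometrically. They stay $O_P(n^{-1/2})$ for up to $\log^2n$ isolated vertices. Patterns with more isolated vertices are handled by (7) with $j_0=\lfloor\log^2n\rfloor$. Thus w.h.p. all constraints hold at any tolerance $\delta=\omega(n^{-1/2})$. ∎
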